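# The Hodge-𝒟-conjecture for all K3 surfaces, and real regulators on their powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Beilinson's Hodge-𝒟-conjecture for $K_1$ of every complex projective K3 surface, every abelian surface and every power of an elliptic curve. More generally, for every K3 surface $X$ and every $k$, real regulators span all symmetric real $(p,p)$-classes on $X^k$. For very general $X$ we determine the span of the regulators on $X^k$ for $k\le 19$, and find that the conjecture fails for $X\times X$. We also prove two vanishing conjectures of Chen and Lewis.

## 1. Introduction

All Chow groups have rational coefficients. Let $Y$ be a smooth projective complex variety. A class $\xi\in \mathrm{CH}^{p+1}(Y,1)$ is represented by a sum $\sum (Z_\alpha,g_\alpha)$, where $Z_\alpha$ has codimension $p$, $g_\alpha\in\mathbb C(Z_\alpha)^*$ and $\sum\operatorname{div} g_\alpha=0$. Its real regulator $r(\xi)\in H^{p,p}(Y,\mathbb R)$ is given by
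$$\langle r(\xi),\omega\rangle=\sum_\alpha\int_{Z_\alpha}\log|g_\alpha|\,\omega .$$
Put $\mathcal H(Y)=\bigoplus_pH^{p,p}(Y,\mathbb R)$, and let $\operatorname{Reg}(Y)\subset\mathcal H(Y)$ be the real span of all regulators.

In this paper the *Hodge-𝒟-conjecture for $Y$* means its $K_1$ case, namely $\operatorname{Reg}(Y)=\mathcal H(Y)$. Beilinson's conjectures [Bei] predict it when $Y$ is defined over $\overline{\mathbb Q}$. It fails for very general surfaces of degree at least $5$ in $\mathbb P^3$ [MS]. Here *very general* means that the parameter point lies on no proper subvariety defined over $\overline{\mathbb Q}$.

### Previous results

The strongest results known to me are the following.

* Chen and Lewis [CL1] proved the conjecture for K3 surfaces and abelian surfaces outside an unspecified proper real-analytic subset of moduli.
* For a general K3 surface $X$, they proved in [CL2] that the reduced regulator on $\mathrm{CH}^3(X\times X,1)$ is nonzero. Chen, Doran, Kerr and Lewis [CDKL] proved that the transcendental regulator is also nonzero. These papers do not determine the image.
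* Chen and Lewis conjectured that the reduced regulator on $\mathrm{CH}^3(X\times X,1)$ vanishes for a very general surface $X\subset\mathbb P^3$ of degree at least $5$ [CL2, Conjecture 1.2].
* They made a similar conjecture for products of very general elliptic curves [CL3, Conjecture 1.1], and proved it assuming a Künneth formula for certain Chow groups.

### New results

**Theorem A.** *For every complex projective K3 surface $X$ and every $k\geq1$, the space $\operatorname{Reg}(X^k)$ contains every $\mathfrak S_k$-invariant class in $\mathcal H(X^k)$.*

**Corollary.** *The Hodge-𝒟-conjecture holds for:*

1. *every projective K3 surface $X$, and its Hilbert square $X^{[2]}$;*
2. *every abelian surface;*
3. *every power $E^n$ of every elliptic curve.*

*If the variety is defined over $\overline{\mathbb Q}$, then cycles defined over $\overline{\mathbb Q}$ suffice.*

In particular, a K3 surface of Picard number $\rho$ always carries at least $20-\rho$ independent indecomposable classes in $\mathrm{CH}^2(X,1)$. We make no claim about Beilinson's finer conjecture over a fixed number field.

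Theorem A is sharp. Let $V\subset H^2(X,\mathbb Q)$ be the primitive cohomology of a polarized K3 surface. The group $SO(V)$ acts on $H^*(X,\mathbb Q)$, trivially on $V^\perp$, and hence on $H^*(X^k,\mathbb Q)$. Let $V_j\subset \operatorname{Sym}^jV$ be the traceless tensors. Let $H_{\rm sym}\subset H^*(X^k,\mathbb Q)$ be the sum of all subrepresentations isomorphic to some $V_j$, $j\ge0$.

**Theorem B.** *Let $X$ be a very general polarized K3 surface of any degree. Then*
$$\operatorname{Reg}(X^k)\subset \mathcal H(X^k)\cap (H_{\rm sym}\otimes\mathbb R).$$
*Equality holds for $k\le19$. It holds for all $k$ if the Hodge class $\bigwedge^{21}V$ on $X^{21}$ is algebraic.*

For $k=2$ the missing summand is $\bigwedge^2V$. The regulators therefore span exactly $232$ of the $404$ dimensions of $H^{2,2}(X\times X,\mathbb R)$. The reduced regulator of [CL2] spans exactly the symmetric part of its target.

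**Theorem C.** *Both conjectures of Chen and Lewis hold. More precisely:*

1. *If $X\subset\mathbb P^3$ is very general of degree $d\ge5$, then $\operatorname{Reg}(X\times X)$ is spanned by algebraic classes.*
2. *If $Y=E_1\times\dots\times E_n$ is a very general product of elliptic curves, then $\operatorname{Reg}(Y)$ consists of the classes in $\mathcal H(Y)$ with no Künneth component involving four or more of the $H^1(E_i)$.*

### Method and credit

Section 3 contains the main construction. Two curves in $|L|$ with no common component cannot share $L^2+1$ points. Applied near a Noether–Lefschetz divisor, this fact produces higher Chow cycles on high powers of the universal K3 surface, with prescribed residues. Their regulators grow logarithmically near the divisor. In Section 4 we use the density of isogeny classes, and the algebraicity of isogenies [Bu, H2], to transport this growth to every K3 surface.

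Detecting regulators by degeneration is the method of [CL1, CL2]. Diagonal identities for finite families of points appear in Voisin [V2]. Bazhov [Ba] used intersections of curves in $|L|$ to reprove the Beauville–Voisin relation [BV]. Relations among Heegner cycles, analogous to Proposition 3.1, were obtained by different methods by Sreekantan [Sr] and recently by Du [Du]. The vanishing theorems use Green's infinitesimal method [Gr], and Kostant's theorem as in Keast–Kerr [KK].

## 2. Regulators in families

We use the following standard facts; see [Bl], [KLM] and [CDKL, §2].

**(R1)** Algebraic correspondences preserve the spaces $\operatorname{Reg}$. These spaces contain all algebraic classes, since $r(Z,2)=\log2\cdot[Z]$.

**(R2)** Let $\pi:\mathcal Y\to T$ be smooth and projective over a smooth base, and let $\xi\in\mathrm{CH}^{p+1}(\mathcal Y,1)$. Let $\mathbb W$ be a direct summand of the weight zero variation $R^{2p}\pi_*\mathbb Q(p)$, and put $\mathcal W=\mathbb W\otimes\mathcal O_T$. The Deligne classes of the $\xi_t$ define a section of $\mathcal W/(F^1+2\pi i\,\mathbb W)$. This section has local holomorphic lifts $\nu$ to $\mathcal W$, and they satisfy $\nabla\nu\in\Omega^1_T\otimes F^0$. Up to a nonzero constant, the $\mathbb W$-component of $r(\xi_t)$ is $(\operatorname{Re}\nu(t))^{0,0}$. In particular $r(\xi_t)$ is continuous in $t$.

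**Lemma 2.1.** *If $Y$ is defined over $\overline{\mathbb Q}$, then $\operatorname{Reg}(Y)$ is spanned by regulators of classes defined over $\overline{\mathbb Q}$.*

*Proof.* Any complex class is a fibre $\xi_t$ of a class on $Y\times T$ defined over $\overline{\mathbb Q}$, with $T$ smooth. The set $T(\overline{\mathbb Q})$ is dense in $T(\mathbb C)$. By continuity, $r(\xi_t)$ is a limit of regulators of classes over $\overline{\mathbb Q}$. Their real span is finite-dimensional, hence closed. ∎

**Lemma 2.2.** *Let $\mathcal Y\to B$ be smooth and projective of relative dimension $2k$, with $B$ smooth and quasi-projective. Let $D=\{t=0\}$ be a smooth divisor and $0\in D$. Suppose that $\zeta\in\mathrm{CH}^k(\mathcal Y_D)$ maps to zero in $\mathrm{CH}^{k+1}(\mathcal Y)$. Then there are a class $\xi\in\mathrm{CH}^{k+1}(\mathcal Y_{B\setminus D},1)$ and points $b_i\in B\setminus D$ tending to $0$ such that, in a flat trivialization near $0$,*
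$$\frac{r(\xi_{b_i})}{\log|t(b_i)|}\longrightarrow[\zeta_0].$$

*Proof.* The localization sequence gives $\xi$ with boundary $\zeta$. Restrict to a smooth curve meeting $D$ transversally at $0$. This commutes with the boundary map.

After shrinking the curve and clearing denominators, represent the restriction by $\sum(Z_\alpha,g_\alpha)$, with each $Z_\alpha$ dominating the curve. Let $Z$ be the disjoint union of resolutions of their closures. We work over a small disc with coordinate $t$, and write $\pi$ for the projection from $Z$.

The $g_\alpha$ define a meromorphic function $g$ on $Z$. Write $Z_0=\sum m_jE_j$. The divisor of $g$ is $\sum a_jE_j$ plus a horizontal divisor, whose support we call $H$. With the appropriate sign of $\xi$, the cycle $\sum a_jE_j$ pushes forward to $\zeta_0$.

Choose smooth metrics for which the canonical sections $s_j,s_H$ of $\mathcal O(E_j),\mathcal O(H)$ have norm at most $1$. Then
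$$\log|g|=\sum a_j\log\|s_j\|+O(1-\log\|s_H\|),\qquad \log|t|=\sum m_j\log\|s_j\|+O(1).$$

Fix a Kähler form $\kappa$ on $Z$ and put $h(t)=\int_{Z_t}\log\|s_H\|\,\kappa^k\le0$. By the Poincaré–Lelong formula,
$$dd^ch=\pi_*\big((\delta_H-c_1(\mathcal O(H)))\wedge\kappa^k\big).$$
This measure has no atom at $0$, because $H$ is horizontal. By Jensen's formula, the mean of $h$ on $|t|=\varepsilon$ is $o(|\log\varepsilon|)$. Since $h\le 0$, there are $t_i\to0$ with $h(t_i)/\log|t_i|\to0$. Along this sequence the error term in $\log|g|$ is negligible.

The function $\sum a_j\log\|s_j\|/\log|t|$ is bounded near $Z_0$. It extends continuously, with value $a_j/m_j$, to the points of $E_j$ lying on no other component. The positive currents $[Z_t]$ converge to $\sum m_j[E_j]$, which gives no mass to the remaining points of $Z_0$. So for every smooth $2k$-form $\Omega$ on the total space,
$$\frac1{\log|t_i|}\int_{Z_{t_i}}\log|g|\,\Omega\longrightarrow\sum a_j\int_{E_j}\Omega .$$
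Every class in $H^{k,k}(Y_0,\mathbb R)$ is induced by such an $\Omega$ whose restrictions to the nearby fibres are harmonic $(k,k)$-forms. This proves the lemma. ∎

## 3. A relation on powers of the universal K3 surface

### 3.1. The family

For the facts about K3 surfaces used here, see [H1, Chapters 2, 5, 8 and 14].

Fix $n\ge18$, and put $N=2n$ and $m=N+1$. There is a projective K3 surface $X_0$ with
$$\operatorname{Pic}X_0=\mathbb ZM\oplus\mathbb ZF,\qquad M^2=-2,\quad F^2=0,\quad M\cdot F=n+1 .$$
Put $L=M+F$, so that $L^2=N$ and $L\cdot M=n-1$.

Since $(aM+bF)^2=-2a(a-b(n+1))$, the only roots are $\pm M$. After applying $-1$ and the reflection in $M$ if necessary, $L$ is ample. The classes $F$ and $(n+1)M+2F$ are then nef. Intersecting with them shows that an effective class $aM+bF$ has $a,b\ge0$.

It follows that $M$ is a smooth rational curve and $|F|$ is a base-point-free pencil. Moreover,
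$$W_0=H^0(L-M)\subset H^0(L)\ \text{ is the only pencil in } |L| \text{ with a fixed curve.}\tag{3.1}$$

Let $f:(\mathcal X,L)\to B$ be the family over a connected affine étale chart of the moduli stack of polarized K3 surfaces, with fibre $(X_0,L)$ at $0$. Thus $\dim B=19$. We shrink $B$ around $0$ whenever needed.

We have $h^0(N_{M/X_0})=0$ and $h^1(N_{M/X_0})=1$. So the relative Hilbert scheme has dimension at least $18$ at $[M]$, and its tangent space $H^0(N_{M/\mathcal X})$ injects into $T_0B$. This injection is not onto: the class $M$ is not proportional to $L$, so it does not remain of type $(1,1)$ to first order in every direction.

Hence, after an étale base change, $M$ deforms to a family $\mathcal M\subset\mathcal X_D$ of smooth rational curves over a smooth connected divisor $D=\{t=0\}$, and
$$\operatorname{im}\big(H^0(N_{M/\mathcal X})\to T_0B\big)=T_0D.\tag{3.2}$$

Write $\mathcal X^k$ for the fibre power over $B$, and $L_j$ for the class $L$ on the $j$th factor. By the moving lemma, a class of positive codimension on $B$ vanishes on a neighbourhood of $0$. So we may assume that $f_*(L^j)=0$ in $\mathrm{CH}^*(B)$ for $j\neq2$. Then
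$$p=\Delta-\tfrac1N(L_1^2+L_1L_2+L_2^2)\in\mathrm{CH}^2(\mathcal X^2)$$
is a symmetric idempotent relative correspondence. It kills $1$, $L$ and $L^2$, and its trace is $24-3=21$. On each fibre it projects onto the primitive cohomology.

Put $\tilde\delta=p_*[\mathcal M]\in\mathrm{CH}^1(\mathcal X_D)$. Its class on $X_0$ is
$$\delta=M-\frac{n-1}{2n}L,\qquad\text{with}\quad \delta^2=-\frac{(n+1)^2}{2n}.$$
Let $\epsilon_k\in\mathrm{CH}^{k+1}(\mathcal X^k)$ be the push-forward of $\tilde\delta^{\times k}\in\mathrm{CH}^k(\mathcal X_D^k)$.

**Proposition 3.1.** *After shrinking $B$ around $0$, we have $\epsilon_k=0$ for $1\le k\le 2n+1$.*

The proof occupies the rest of this section.

### 3.2. The base loci of pencils

Near $0$, the spaces $H^0(X_b,L)$ form a vector bundle of rank $n+2$. Over $D$, the sections vanishing on $\mathcal M$ form a subbundle of rank $2$, because $H^i(X_0,F)=0$ for $i>0$. Trivialize the bundle so that this subbundle is constant, equal to $W_0$.

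Let $G=\mathrm{Gr}(2,n+2)$, of dimension $N$, with tautological subbundle $\mathcal U$. Let $P$ be the blow-up of $G\times B$ along $\{W_0\}\times D$. Its exceptional divisor $E$ is a $\mathbb P^N$-bundle over $D$. Let $\phi$ be the tautological section of $\mathcal U^\vee\otimes L$ on $G\times\mathcal X$.

**Lemma 3.2.** *After shrinking $B$, the cycle of zeros of $\phi$ on $P\times_B\mathcal X$ is $z+e$, where $e=[E\times_D\mathcal M]$ and $z$ is effective of codimension $2$, finite of degree $N$ over $P$.*

*Proof.* The derivative of $\phi$ along $\{W_0\}\times M$ is a map
$$d\phi:N_{M/\mathcal X}\oplus (T_{W_0}G\otimes\mathcal O_M)\to W_0^\vee\otimes L|_M .$$
Since $|F|$ has no base points, it embeds $N_{M/X_0}$ as a subbundle. Let $\mathcal Q$ be the quotient line bundle. We obtain a linear map
$$\psi:T_0B\oplus T_{W_0}G\to H^0(M,\mathcal Q),$$
which kills $T_0D$.

We claim that $\ker\psi=T_0D$. If $\psi(b,u)=0$, then $b$ has unique local lifts $\tilde b$ to $N_{M/\mathcal X}$ with $d\phi(\tilde b,u)=0$. These lifts glue, so $b\in T_0D$ by (3.2). We may therefore assume $b=0$. Then $\tilde b\in H^0(N_{M/X_0})=0$, so $u:W_0\to H^0(L)/W_0$ vanishes after restriction to $M$. Since $W_0=H^0(L-M)$, this forces $u=0$.

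Locally on $\mathcal X$, write $\mathcal M=\{t=y=0\}$. Let $\varepsilon$ be a local equation of $E$. On $P\times_B\mathcal X$ we can then write $\phi=y\,\mathbf a+\varepsilon\,\mathbf b$, where $\mathbf a$ and $\mathbf b$ are $\mathbb C^2$-valued. For $[v]\in E_0$, the restriction of $\det(\mathbf a,\mathbf b)$ to $\{[v]\}\times M$ is a local expression for $\psi(v)$. By the claim, it has finitely many zeros. Wherever the determinant is nonzero, the ideal of $\phi$ is $(y,\varepsilon)$.

Thus $E\times_D\mathcal M$ is a component of multiplicity one, and the other components have finite fibres over $E_0$. By (3.1) they also have finite fibres over the rest of $P_0$. By properness, they are finite over $P$ after shrinking $B$. They have codimension at most $2$, hence exactly $2$. Their total degree is $L^2=N$. ∎

Put $\sigma=c_1(\mathcal U^\vee)$ and $\tau=c_2(\mathcal U^\vee)$. The lemma gives
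$$z=c-e,\qquad\text{where } c=c_2(\mathcal U^\vee\otimes L)=\tau+\sigma L+L^2 .$$

For a class $\gamma$ on $P\times_B\mathcal X$, define a class on $P\times_B\mathcal X^m$ by
$$\Phi(\gamma)=\sum_{\Pi}\ \prod_{I\in\Pi}(-1)^{|I|-1}(|I|-1)!\;\Delta_{I*}\gamma .$$
Here $\Pi$ runs over the partitions of $\{1,\dots,m\}$, and $\Delta_I$ is the diagonal embedding into the factors indexed by $I$. The product is the external product over $P$.

**Lemma 3.3.** *In $\mathrm{CH}^{m+1}(\mathcal X^m)$ we have $[\mathcal M\times_D\dots\times_D\mathcal M]=\int_G\Phi(c)$.*

*Proof.* We first show that $\Phi(z)=0$. Each term is a proper intersection whose components are finite and surjective over $P$. So it suffices to check the equality of cycles on a general fibre, where $z=x_1+\dots+x_N$.

On that fibre, $\prod_{I\in\Pi}\Delta_{I*}z$ is the sum of the points $(x_{a(1)},\dots,x_{a(m)})$ over all maps $a:\{1,\dots,m\}\to\{1,\dots,N\}$ that are constant on the blocks of $\Pi$. By Möbius inversion on the partition lattice, $\Phi(z)$ is the sum over injective maps. There are none, since $m>N$.

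Now expand $0=\Phi(c-e)$ and push forward to $\mathcal X^m$. The terms without $e$ give $\int_G\Phi(c)$.

Consider a term with $j\ge1$ factors $e$. The bundle $\mathcal U$ is trivial on $E$. By the self-intersection formula, the term is the push-forward from $E\times_D\mathcal X_D^m$ of $c_1(\mathcal O_E(-1))^{j-1}$ times a class pulled back from $\mathcal X^m_D$. Integration over $\mathbb P^N$ kills it unless $j=N+1=m$.

The only term with $j=m$ has all blocks of size one. It contributes $(-1)^m(-1)^N=-1$ times $[\mathcal M\times_D\dots\times_D\mathcal M]$. ∎

### 3.3. Projecting the relation

Let $A_k$ be the $\mathfrak S_k$-invariant part of $p^{\otimes k}\,\mathrm{CH}^*(\mathcal X^k)$. The averaged external product makes $A=\bigoplus_{k\ge0}A_k$ a commutative ring. Define the *excess* of a homogeneous class in $A_k$ to be its codimension minus $k$. Thus $\epsilon_k\in A_k$ has excess $1$.

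Let $\Delta^{(a)}:\mathcal X\to\mathcal X^a$ be the small diagonal, with $\Delta^{(0)}=f$. Put
$$\theta_{a,j}=p^{\otimes a}\Delta^{(a)}_*(L^j).$$
This class has excess $a+j-2$. We know that $\theta_{0,j}=0$ for $j\ne2$, and that $\theta_{1,j}=0$ for $j\le2$. So the only possibly nonzero $\theta_{a,j}$ of excess at most $1$ are
$$\theta_{0,2}=2n,\qquad q:=\theta_{2,0}=p,\qquad\beta_2:=\theta_{2,1},\qquad\beta_3:=\theta_{3,0}.$$
The first two have excess $0$, and the last two have excess $1$.

Multiply the identity of Lemma 3.3 by $L_{k+1}\cdots L_m$, push forward to $\mathcal X^k$, and apply $p^{\otimes k}$. The left side becomes $(n-1)^{m-k}\epsilon_k$. On the right, a block with $a$ retained indices and $b$ integrated indices contributes
$$w_{a,b}=(-1)^{a+b-1}(a+b-1)!\,(\tau\theta_{a,b}+\sigma\theta_{a,b+1}+\theta_{a,b+2}).$$
The exponential formula for set partitions gives
$$\frac{(n-1)^{m-k}}{k!\,(m-k)!}\,\epsilon_k=[x^ky^{m-k}]\int_G\exp\Big(\sum_{a+b>0}w_{a,b}\frac{x^ay^b}{a!\,b!}\Big).$$

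Only terms of total excess $1$ survive the integration. No factor has negative excess, so we may discard all factors of excess at least $2$. The exponent becomes
$$2n\sigma y-n\tau y^2-\tfrac12\tau q\,x^2+(\tau y-\tfrac12\sigma)\beta_2\,x^2+\tfrac13\tau\beta_3\,x^3 .$$
We take the terms linear in $\beta_2,\beta_3$. This gives $\epsilon_1=0$. For $k=2r+s\le m$ with $s\in\{2,3\}$ and $r\ge 0$, it gives
$$\frac{(n-1)^{m-k}}{k!\,(m-k)!}\,\epsilon_k=\frac{(-1/2)^r}{r!}\,J_{s,r}\;q^r\beta_s,\tag{3.3}$$
where
$$J_{2,r}=\int_G\tau^r(\tau-\tfrac12\sigma)\exp(2n\sigma-n\tau),\qquad J_{3,r}=\tfrac13\int_G\tau^{r+1}\exp(2n\sigma-n\tau).$$

The class $\tau^r$ is that of $\mathrm{Gr}(2,n+2-r)\subset G$. On $\mathrm{Gr}(2,3)$ we have $\sigma^2=\tau=1$. On $\mathrm{Gr}(2,4)$ we have $\sigma^4=2$ and $\sigma^2\tau=\tau^2=1$. Hence
$$\begin{aligned}J_{2,n-1}&=1-n,& J_{2,n-2}&=-\tfrac n3(4n^2-9n+3),\\ J_{3,n-1}&=\tfrac13,& J_{3,n-2}&=\tfrac n3(2n-1).\end{aligned}\tag{3.4}$$

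### 3.4. The vanishing of $\beta_2$ and $\beta_3$

By (3.3), it remains to show that $\beta_2=\beta_3=0$. On each fibre these are the Beauville–Voisin relations. We need them on the total space, across $D$.

Define $\Lambda:A_k\to A_{k-2}$ to be $k(k-1)$ times the contraction of the last two factors with the diagonal. Set $\Lambda=0$ on $A_0$ and $A_1$. Then
$$\Lambda q=q\Lambda+4k+42\quad\text{on }A_k.\tag{3.5}$$
Indeed, for $\gamma\in A_k$, the product $q\gamma$ is an average over the $(k+2)(k+1)$ placements of the two factors of $p$. These fall into three types:

* in two placements both factors are contracted, and each gives $21\gamma$;
* in $4k$ placements exactly one is contracted, and each gives $\gamma$;
* the remaining placements together give $q\Lambda\gamma$.

If a polynomial $\chi$ annihilates $\Lambda q$ on $A_{k-2}$, then $x\chi(x)$ annihilates $q\Lambda$ on $A_k$. By (3.5) and induction, $\Lambda q$ is annihilated on each $A_k$ by a polynomial whose roots are positive integers. Therefore
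$$q\text{ is injective, and }\Lambda q-\mu\text{ is injective for every }\mu\in\mathbb Q\setminus\mathbb Z.\tag{3.6}$$

The definition of $\epsilon_k$ gives $\Lambda\epsilon_k=k(k-1)\,\delta^2\,\epsilon_{k-2}$. Take $k=2n-2+s$, and substitute (3.3) on both sides. We obtain
$$(\Lambda q-\mu_s)(q^{n-2}\beta_s)=0,\qquad\text{where}\quad \mu_s=\frac{(4-s)(5-s)(n+1)^2}{n(n-1)}\cdot\frac{J_{s,n-2}}{J_{s,n-1}} .$$
By (3.4),
$$\mu_2=\frac{2(n+1)^2(4n^2-9n+3)}{(n-1)^2},\qquad\mu_3=\frac{2(n+1)^2(2n-1)}{n-1}.$$
The numerators are congruent to $-16$ and $8$ modulo $n-1$. Since $n\ge18$, neither $\mu_s$ is an integer. So (3.6) gives $\beta_2=\beta_3=0$, and Proposition 3.1 follows. ∎

## 4. Proof of Theorem A and its corollary

We use the following theorem of Buskin [Bu]; see also Huybrechts [H2].

> Every Hodge isometry $H^2(X',\mathbb Q)\to H^2(X,\mathbb Q)$ between complex projective K3 surfaces is induced by an algebraic cycle.

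Let $X$ be any projective K3 surface. Choose an ample class $\ell$, with $\ell^2=2d$, and put $V=\ell^\perp\subset H^2(X,\mathbb Q)$.

**Proposition 4.1.** *For every $u\in V^{1,1}_{\mathbb R}$ and every $k\ge1$, we have $u^{\otimes k}\in\operatorname{Reg}(X^k)$.*

*Proof.* Choose an integer $a$ such that $n=da^2\ge\max(18,k)$, and take the family of Section 3 for this $n$. Let $V'=L^\perp\subset H^2(X_0,\mathbb Q)$. By the local Torelli theorem, a small ball $U\subset B$ around $0$ is identified with an open subset of the period domain of $V'$.

Apply Lemma 2.2 to $\tilde\delta^{\times k}$, as Proposition 3.1 allows, and project the regulators by $p^{\otimes k}$. We obtain a continuous map $\eta:U\setminus D\to (V'_{\mathbb R})^{\otimes k}$ and points $b_i\to0$ such that
$$\eta(b)\in\operatorname{Reg}(X_b^k)\ \text{ for all }b\in U\setminus D,\qquad\frac{\eta(b_i)}{\log|t(b_i)|}\to\delta^{\otimes k}.$$

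Since $(a\ell)^2=L^2$, Witt's theorem shows that $V$ and $V'$ are isometric over $\mathbb Q$. Let $\mathcal I$ be the space of real isometries $V_{\mathbb R}\to V'_{\mathbb R}$. The rational isometries are dense in $\mathcal I$, because a real orthogonal transformation is a product of reflections, and each reflection is a limit of rational ones.

The map $b(g)=g(H^{2,0}(X))$ from $\mathcal I$ to the period domain is continuous and open. Indeed, it is an orbit map for a transitive Lie group action.

Suppose that $g$ is rational and $b(g)\in U\setminus D$. Then $g^{-1}$, extended by $L\mapsto a\ell$, is a Hodge isometry $H^2(X_{b(g)},\mathbb Q)\to H^2(X,\mathbb Q)$. It is algebraic, so (R1) gives
$$(g^{-1})^{\otimes k}\,\eta(b(g))\in\operatorname{Reg}(X^k).\tag{4.1}$$
The space $\operatorname{Reg}(X^k)$ is closed. By density and continuity, (4.1) holds for every $g\in\mathcal I$ with $b(g)\in U\setminus D$.

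We may assume $u\neq0$. Since $V^{1,1}_{\mathbb R}$ is negative definite, we can rescale $u$ so that $u^2=\delta^2$. There is then a real isometry $g_0\in\mathcal I$ with $b(g_0)=0$ and $g_0u=\delta$. By openness, for large $i$ we can choose $g_i\to g_0$ with $b(g_i)=b_i$. Apply (4.1) to $g_i$, divide by $\log|t(b_i)|$, and let $i\to\infty$. The limit is $u^{\otimes k}$. ∎

*Proof of Theorem A.* Identify the $\mathfrak S_k$-invariant classes with $\operatorname{Sym}^kH^*(X,\mathbb R)$, and let $\omega$ span $H^{2,0}(X)$. In the symmetric algebra, the sums of real $(p,p)$-classes form the subalgebra generated by $H^0(X)$, $\ell$, $H^4(X)$, $V^{1,1}_{\mathbb R}$ and $\omega\bar\omega$.

The primitive part of the diagonal is a nonzero real multiple of $\omega\bar\omega$ plus an element of $\operatorname{Sym}^2V^{1,1}_{\mathbb R}$. We may therefore use it as a generator in place of $\omega\bar\omega$.

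So every class in question is a real combination of symmetrized products of an algebraic class with an element of some $\operatorname{Sym}^jV^{1,1}_{\mathbb R}$. The tensors $u^{\otimes j}$ span the latter space. Proposition 4.1 and (R1) complete the proof. ∎

*Proof of the Corollary.* We use repeatedly that a surjective morphism of Hodge structures is surjective on real $(p,p)$-classes.

(1) For $X$, take $k=1$ in Theorem A. The cohomology of $X^{[2]}=\mathrm{Bl}_\Delta(X^2)/\mathfrak S_2$ is the image of $\operatorname{Sym}^2H^*(X)\oplus H^*(X)$ under algebraic correspondences.

(2) Let $A$ be an abelian surface with Kummer surface $X$. An algebraic correspondence maps $H^2(X)$ onto $H^2(A)$. Hence, for every $j$, the space $\operatorname{Reg}(A^j)$ contains all real $(j,j)$-classes in $\operatorname{Sym}^jH^2(A)$. The case $j=1$ proves (2).

(3) Put $H=H^1(E,\mathbb Q)$. The $SL(H)$-invariants in the cohomology of a power of $E$ are generated by divisor classes. So all $SL(H)$-equivariant maps between such cohomology groups are algebraic. The even cohomology of $E^n$ is a sum of representations $\operatorname{Sym}^{2j}H$, and each of these is a quotient of $\operatorname{Sym}^jH^2(E^2)$. Now apply the statement just proved to $A=E^2$.

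The assertion over $\overline{\mathbb Q}$ is Lemma 2.1. ∎

## 5. Proofs of Theorems B and C(2)

Keep the notation of (R2), with $T$ connected. Write $W^c=W^{c,-c}$ for the Hodge components of a fibre of $\mathbb W$. Let $\mathsf h$ be the operator that acts on $W^c$ by $c$.

**Lemma 5.1.** *Assume the following.*

(a) *The Lie algebra of the Zariski closure of the monodromy on $W_{\mathbb C}$ is semisimple, contains $\mathsf h$, and has no nonzero invariants.*

(b) *At every $t\in T$ and for every $c\geq 1$, the complex*
$$W^c\to\Omega^1_{T,t}\otimes W^{c-1}\to\Omega^2_{T,t}\otimes W^{c-2}\tag{5.1}$$
*induced by $\nabla$ on the fibres at $t$ is exact in the middle.*

*Then the $\mathbb W$-component of $r(\xi_t)$ is zero for all $t$.*

*Proof.* The form $\nabla\nu\in\Omega^1\otimes F^0$ is closed. Using (b) for $c=1,2,\dots$ in turn, we can subtract a local section of $F^1$ to make $\nu$ flat.

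Since $W_{\mathbb Q}$ is countable, two flat lifts differ locally by an element of $2\pi i\,\mathbb W$ plus a flat section of $F^1$. The flat sections of $F^1$ form a monodromy-stable subspace on which $\mathsf h$ has only positive eigenvalues. A semisimple Lie algebra acts with trace zero, so this subspace is zero.

The real parts of the flat lifts therefore glue to a global flat section of $\mathbb W_{\mathbb R}$. It vanishes by (a). ∎

We apply the lemma as follows. A higher Chow class on a very general fibre of a family over $T_0$ is defined over a finitely generated extension of $\overline{\mathbb Q}(T_0)$. It therefore spreads out over some $T$ that is smooth over $T_0$. After cutting $T$ through the given complex point and shrinking, we may assume that $T\to T_0$ is étale.

This base change preserves tangent spaces, and replaces the monodromy group by a subgroup of finite index. So it suffices to check (a) and (b) on $T_0$.

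*Proof of Theorem B.* Let $T_0$ be a connected moduli space of polarized K3 surfaces with sufficiently fine level structure. Its monodromy group is arithmetic, so the Lie algebra of its Zariski closure is $\mathfrak g=\mathfrak{so}(V_{\mathbb C})$. The Hodge grading gives $\mathfrak g=\mathfrak g^{-1}\oplus\mathfrak g^0\oplus\mathfrak g^1$, and the tangent space of $T_0$ is $\mathfrak g^{-1}$.

Let $W$ be the $SO(V)$-stable complement of $H_{\rm sym}$ in $H^{2p}(X^k)$. Condition (a) is clear. The middle cohomology of (5.1) is the $c$-eigenspace of $\mathsf h$ on the Lie algebra cohomology $H^1(\mathfrak g^{-1},W_{\mathbb C})$.

Consider an irreducible constituent $W_\lambda$ with highest weight $(\lambda_1\ge\dots\ge\lambda_{10}\ge0)$, where $\mathsf h$ reads off the first coordinate. Kostant's theorem [Ko] says that $H^1(\mathfrak g^{-1},W_\lambda)$ is an irreducible $\mathfrak g^0$-module with extremal weight
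$$-(\lambda_2-1,\ \lambda_1+1,\ \lambda_3,\dots,\lambda_{10}).$$
So $\mathsf h$ acts on it by $1-\lambda_2$. The representations with $\lambda_2=0$ are exactly the $V_j$, and these do not occur in $W$. Thus (b) holds, and the inclusion follows.

For equality, note that $H^*(X^k)$ is a sum of algebraically embedded copies of $V^{\otimes a}$ with $a\le k$. By Theorem A, it suffices to show that every $SO(V)$-equivariant map $\operatorname{Sym}^jV\to V^{\otimes a}$ is algebraic.

By the first fundamental theorem of invariant theory, the invariants in $V^{\otimes(j+a)}$ are spanned by products of copies of the quadratic form and at most one determinant. The quadratic form is algebraic. A determinant survives symmetrization in the first $j$ factors only if at least $20$ of its $21$ factors are among the other $a$. This is impossible for $k\le19$. ∎

*Proof of Theorem C(2).* The even cohomology of $Y$ is a sum of Tate twists of the spaces $W_I=\bigotimes_{i\in I}H^1(E_i)$, with $|I|=2j$. For $j\le1$, their real $(p,p)$-classes lie in $\operatorname{Reg}(Y)$, by the Corollary and (R1).

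Let $j\ge2$, and let $T_0$ be a product of modular curves. The monodromy Lie algebra is $\mathfrak{sl}_2^n$, so (a) holds. The complex of which (5.1) is a graded piece is a tensor product of two-term complexes, one for each $i$:

* for $i\in I$, the groups $H^0$ and $H^1$ have $\mathsf h$-degrees $-\frac12$ and $\frac32$;
* for $i\notin I$, they have degrees $0$ and $1$.

So $H^1$ of the product lies in degrees $2-j$ and $1-j$. Both are at most $0$, which proves (b). ∎

## 6. Proof of Theorem C(1)

Let $X=\{F=0\}$ and $S=\mathbb C[x_1,\dots,x_4]$. Let $J$ be the Jacobian ideal of $F$, put $R=S/J$, and set $a=d-4\ge1$.

By Macaulay's theorem, $R_j=0$ for $j>4d-8$, and multiplication into $R_{4d-8}\cong\mathbb C$ is a perfect pairing. By Griffiths' theorem, $H^{2-j,j}_{\rm prim}\cong R_{a+jd}$, and a tangent vector $w\in S_d$ to the space of equations acts by multiplication, after rescaling. See [V1, Chapter 6] for both results.

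Put $\mathsf P=\operatorname{Sym}(S_d)$, and write $[w]\in\mathsf P_1$ for $w\in S_d$. Then $\mathsf M=\bigoplus_{j\ge0}R_{a+jd}$ is a graded $\mathsf P$-module, concentrated in degrees $0,1,2$. Let $K$ be the kernel of the surjection $\mathsf P\otimes S_a\to\mathsf M$.

**Proposition 6.1.** *The module $K$ is generated in degree $1$, and $Q=(K\otimes_{\mathsf P}\mathsf M)_3$ has dimension at most $\dim S_d$.*

*Proof that this implies Theorem C(1).* Put $V=H^2_{\rm prim}(X)$. Apart from algebraic classes, $H^*(X\times X)$ consists of Tate twists of $V$ and of the traceless part $(V\otimes V)_0$. The monodromy is Zariski dense in $O(V)$ [Bea], so condition (a) of Lemma 5.1 holds for both.

The dual of (5.1) is part of a Koszul complex. For $V$, its middle homology is $\operatorname{Tor}^{\mathsf P}_1(\mathsf M,\mathbb C)_{c+1}$. This vanishes for $c\ge1$, because $K$ is generated in degree $1$.

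For $V\otimes V$, the middle homology is
$$\operatorname{Tor}^{\mathsf P}_1(\mathsf M,\mathsf M)_{c+2}\subset(K\otimes_{\mathsf P}\mathsf M)_{c+2}.$$
To see this, use the Koszul resolution of the diagonal. The sign $(-1)^j$ on the second factor $\mathsf M_j$ converts $w\otimes1+1\otimes w$ into $w\otimes1-1\otimes w$.

This homology vanishes for $c\ge2$, and has dimension at most $\dim S_d$ for $c=1$. The invariant line in $V\otimes V$ already contributes a copy of $S_d$ for $c=1$. So (b) holds for $(V\otimes V)_0$, and Lemma 5.1 applies. ∎

*Proof of Proposition 6.1.* Let $j\ge d-1$. Call a bilinear map $\beta$ on $S_e\times R_j$ *balanced* if
$$\beta(x_iv,x_lr)=\beta(x_lv,x_ir)$$
for all $i,l,v,r$. On monomials, a balanced map depends only on the product. Since $S_eJ_j=J_{e+j}$, it factors through $R_{e+j}$. In particular it vanishes if $e+j>4d-8$.

**Step 1: generators.** There is an exact sequence $0\to K'\to K\to\mathsf J\to0$, where
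$$K'=\ker\Big(\mathsf P\otimes S_a\to\bigoplus_j S_{a+jd}\Big),\qquad \mathsf J=\bigoplus_j J_{a+jd}.$$
For $u\in S_{d-1}$, put
$$k_{ij}(u)=[ux_i]\,x_j-[ux_j]\,x_i\in\mathsf P\otimes S .$$
The elements $k_{ij}(u)v$, with $v\in S_{a-1}$, generate $K'$. Indeed, in a monomial $[w_1]\cdots[w_h]s$ they let us exchange a variable of $s$ with a variable of any $w_l$. Since $a\geq1$, such exchanges produce every rearrangement of the variables.

The module $\mathsf J$ is generated by the elements $s\,\partial_iF$, with $s\in S_{a+1}$. These have degree $1$. Hence $K$ is generated in degree $1$.

Consider the map $(s,r)\mapsto s\,\partial_iF\otimes r$ from $S_{a+1}\times R_{a+2d}$ to $\mathsf J\otimes_{\mathsf P}\mathsf M$. It is balanced, because a factor $x_lu\in S_d$ can be moved across the tensor sign. Its total degree is $4d-7$, so it vanishes. Thus $(\mathsf J\otimes_{\mathsf P}\mathsf M)_3=0$, and $Q$ is spanned by the elements $k_{ij}(u)v\otimes r$ with $r\in R_{a+2d}$.

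**Step 2: for fixed $i,j,u$, the element $k_{ij}(u)v\otimes r$ depends only on $vr\in R_{4d-9}$.** This is trivial for $a=1$. For $a\ge2$, fix $v'\in S_{a-2}$. For $r\in R_{a+2d-1}$, put
$$T_{ij,lh}(u,r)=k_{ij}(u)x_hv'\otimes x_lr-k_{ij}(u)x_lv'\otimes x_hr .$$
For $u'\in S_{d-1}$ and $r'\in R_{a+d}$, we have
$$T_{ij,lh}(u,u'r')=k_{ij}(u)\,k_{lh}(u')\,v'\otimes r'=T_{lh,ij}(u',ur').$$
The right side depends on $u$ and $r'$ only through their product, so $T_{ij,lh}$ is balanced. Its total degree is $4d-6$, so it vanishes. This says that $(v,r)\mapsto k_{ij}(u)v\otimes r$ is balanced, as required.

**Step 3: a cyclic relation.** Fix $i,j,l$ and $v$. For $r\in R_{a+2d-1}$, put
$$U(u,r)=\sum_{\rm cyc}k_{ij}(u)v\otimes x_lr,$$
where the sum is over the cyclic permutations of $(i,j,l)$.

The expression $\sum_{\rm cyc}[u'x_l]\,k_{ij}(u)$ is a $3\times3$ determinant, and is antisymmetric in $u$ and $u'$. So for $u',u''\in S_{d-1}$ and $r''\in R_{a+1}$, the element $U(u,u'u''r'')$ is antisymmetric in $(u,u')$ and symmetric in $(u',u'')$. It is therefore zero. Such products span $R_{a+2d-1}$, so $U=0$.

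**Step 4: counting functionals.** Let $\lambda\in Q^\vee$. By Step 2 and Macaulay duality, there are unique linear forms $h_{ij}(u)\in R_1=S_1$ with
$$\lambda(k_{ij}(u)v\otimes r)=h_{ij}(u)\,vr\in R_{4d-8}\cong\mathbb C .$$
By Step 3 and duality, $\sum_{\rm cyc}x_lh_{ij}(u)=0$ in $R_2=S_2$. Exactness of the Koszul complex of $x_1,\dots,x_4$ then gives
$$h_{ij}(u)=\varphi_i(u)x_j-\varphi_j(u)x_i$$
for unique functionals $\varphi_i\in S_{d-1}^\vee$.

For $w\in S_{d-2}$ we have $\sum_{\rm cyc}k_{ij}(wx_l)=0$, and hence $\sum_{\rm cyc}h_{ij}(wx_l)=0$. For distinct $i,j,l$, the coefficient of $x_j$ gives $\varphi_i(wx_l)=\varphi_l(wx_i)$. So $\varphi_i(u)=\varphi(ux_i)$ for a single functional $\varphi\in S_d^\vee$.

By Step 1, the linear map $\lambda\mapsto\varphi$ is injective. Hence $\dim Q\le\dim S_d$. ∎
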